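\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\var}{\operatorname{var}}

\begin{document}
\title[Balls and spheres in certain Banach spaces]{On the Lipschitz equivalence of the ball and the sphere in $\ell_1$, $c_0$ and related spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Banach space containing $c_0$ or a complemented copy of $\ell_1$. Using running maxima we split off a half-line from $X$ by an explicit bi-Lipschitz map. It follows that $X$ is Lipschitz equivalent to its closed half-spaces and to the exterior of a ball, that its closed unit ball is Lipschitz homogeneous, and that this ball has a Lipschitz involution without approximate fixed points. If $X$ is isomorphic to its hyperplanes, which is automatic when $X$ is separable, the ball is Lipschitz equivalent to the sphere. This settles the ball and sphere problem for $\ell_1$, $c_0$, $\ell_\infty$, $L_1$, $C[0,1]$ and all separable non-reflexive Banach lattices. The method applies to the James spaces as well.
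\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
Let $X$ be an infinite-dimensional real Banach space, with closed unit ball $B_X$ and unit sphere $S_X$. In \cite{Kl} Klee found that the ball of Hilbert space is homeomorphic to its sphere, so that topology does not distinguish the boundary points of the ball from the interior ones. The same holds for every $X$, see \cite{BP}.

Part of this picture survives for Lipschitz maps. After a first result of Nowak \cite{No}, it was proved in \cite{BS} that $S_X$ is always a Lipschitz retract of $B_X$. Bijections are harder to come by. It is an old problem whether $B_X$ is Lipschitz equivalent to $S_X$, and whether a bi-Lipschitz map of $B_X$ onto itself can take the centre to a point of the sphere, see \cite[Chapter 9]{BL}. The close relation between these two questions was worked out by Nahum \cite{Na}. A third question, from metric fixed point theory, is whether $B_X$ has a Lipschitz involution with no fixed point (see \cite{GK} for the background).

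We answer all three affirmatively for $\ell_1$, $c_0$, $\ell_\infty$, $L_1$, $C[0,1]$ and many other non-reflexive spaces. The precise statement is Theorem \ref{main}. We know of no earlier answer for any of these spaces. The method needs non-reflexivity, and in particular we prove nothing about $\ell_p$ for $1<p<\infty$.

Everything comes from one formula. To a sequence $b\in c_0$ we attach the number $q_0$ and the non-negative sequence $a$, where
\begin{equation}\label{pitman}
q_n=\sup_{k>n}b_k,\qquad a_n=q_{n-1}+q_n-b_n .
\end{equation}
This is a form, for real sequences read from infinity, of Pitman's transform $2M-X$ of a path \cite{Pi}. That Pitman's transform is undone by a running minimum, once one real parameter is known, is familiar in probability and in the theory of crystals \cite{BBO}. The point here is that for infinite sequences the parameter $q_0$ is free: whatever $a$ is, it ranges over all of $[0,\infty)$. Thus a linear space is a product in which one factor has a boundary.

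\section{Definitions.}
All Banach spaces are real, and $\R_+=[0,\infty)$. Products carry the sum of the metrics.

A \emph{Lipschitz equivalence} is a Lipschitz bijection with Lipschitz inverse. We write $A\sim A'$ if there is one from $A$ onto $A'$. A \emph{cone} is a subset of a Banach space which is stable under multiplication by $\R_+$. It need not be convex. For cones $K,K'$ we write $K\approx K'$ if there is a Lipschitz equivalence $g:K\to K'$ which is \emph{homogeneous}, that is $g(sx)=sg(x)$ for $s\geq 0$. Both relations are compatible with finite products.

\begin{definition}
A metric space $A$ is \emph{Lipschitz homogeneous} if there is an $L$ such that any point of $A$ can be sent to any other by a bijection $g:A\to A$ with $g$ and $g^{-1}$ both $L$-Lipschitz.
\end{definition}

Homogeneous maps descend to spheres, by the following standard observation.

\begin{lemma}\label{radial}
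Let $K\subset X$ and $K'\subset X'$ be cones and let $g:K\to K'$ be a homogeneous bijection with $g$ and $g^{-1}$ both $L$-Lipschitz. Then $x\mapsto g(x)/\|g(x)\|$ is a bijection from $K\cap S_X$ onto $K'\cap S_{X'}$, and both it and its inverse are $2L^2$-Lipschitz.
\end{lemma}
\begin{proof}
We have $\|g(x)\|\geq 1/L$ when $\|x\|=1$, and $y\mapsto y/\|y\|$ is $2L$-Lipschitz on $\{\|y\|\geq 1/L\}$. The inverse is given by the same formula with $g^{-1}$ in place of $g$.
\end{proof}

\section{Sequences of finite variation.}
For $1\leq p<\infty$ the \emph{$p$-variation} of a finite or infinite real sequence $v$ is the seminorm
$$\var_p(v)=\sup\Big\{\Big(\sum_{j=1}^r|v_{k_j}-v_{k_{j-1}}|^p\Big)^{1/p}\ :\ r\geq 1,\ k_0\leq k_1\leq\dots\leq k_r\Big\}.$$
Let $J_p$ be the Banach space of those $v=(v_n)_{n\geq1}\in c_0$ for which $\|v\|=\var_p(v)$ is finite. Then $J_2$ is the space of James, and $v\mapsto(v_n-v_{n+1})_n$ is an isometry from $J_1$ onto $\ell_1$. For $v\in J_p$ we have
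\begin{equation}\label{shift}
\|v\|_\infty\leq\var_p(v),\qquad \var_p(s,v_1,v_2,\dots)\leq |s|+2\var_p(v).
\end{equation}
In particular $J_p$ is isomorphic to $\R\oplus J_p$.

Running maxima are Lipschitz for the $p$-variation. This is known from the study of Skorokhod's reflection map \cite{FS}. We prove the version that we need.

\begin{lemma}\label{between}
Let $u=(u_n)_{n\geq0}$ and $v=(v_n)_{n\geq 0}$ be real sequences satisfying one of the following conditions.
\begin{enumerate}
\item $u_0=v_0$, and $u_n$ lies between $v_n$ and $u_{n-1}$ for all $n\geq1$.
\item Both sequences tend to $0$, and $u_n$ lies between $v_n$ and $u_{n+1}$ for all $n\geq 0$.
\end{enumerate}
Then $\var_p(u)\leq\var_p(v)$.
\end{lemma}
\begin{proof}
In the first case write $u_n=\theta_nv_n+(1-\theta_n)u_{n-1}$ with $\theta_n\in[0,1]$. Mark the index $0$, and mark each $n\geq 1$ independently with probability $\theta_n$. Let $k(n)$ be the largest marked index not exceeding $n$. By induction $u_n$ is the expectation of $v_{k(n)}$. Since $k$ is non-decreasing, the sequence $(v_{k(n)})_n$ always has $p$-variation at most $\var_p(v)$. Minkowski's inequality gives the claim. The argument is the same for finite sequences.

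In the second case fix $N$, replace $v_N$ by $u_N$, and apply the first case to the indices $N,N-1,\dots,0$. This gives
$$\var_p(u_0,\dots,u_N)\leq\var_p(v_0,\dots,v_{N-1},u_N)\leq\var_p(v)+|u_N-v_N|.$$
Now let $N\to\infty$.
\end{proof}

The lemma will apply because each of the numbers
\begin{equation}\label{maxmin}
\max(r,s)-\max(r',s'),\qquad \min(r,s)-\min(r',s')
\end{equation}
lies between $r-r'$ and $s-s'$.

\begin{definition}
A Banach space is \emph{admissible} if it has a subspace isomorphic to $c_0$, or a complemented subspace isomorphic to $J_p$ for some $1\leq p<\infty$.
\end{definition}

The copy of $c_0$ is not required to be complemented. All infinite-dimensional spaces $C(K)$ and $L_1(\mu)$ are admissible, and so are all infinite-dimensional $C^*$-algebras and the trace class. Every non-reflexive Banach lattice contains $c_0$ or a complemented copy of $\ell_1$ \cite[Sections 2.3 and 2.4]{MN}, so it is admissible too. This includes the non-reflexive spaces with an unconditional basis.

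\begin{lemma}\label{hyper}
Let $X$ be admissible. Then its closed hyperplanes are admissible. Moreover $X$ is isomorphic to $X\oplus\R$ if it is separable, or a dual space, or has a complemented copy of some $J_p$.
\end{lemma}
\begin{proof}
A space with a complemented copy of $J_p$, $c_0$ or $\ell_\infty$ is isomorphic to its sum with $\R$, because these three spaces are. In a separable space every copy of $c_0$ is complemented, by Sobczyk's theorem. A dual space containing $c_0$ contains $\ell_\infty$, by a theorem of Bessaga and Pe\l czy\'nski, and $\ell_\infty$ is always complemented. See \cite[Sections 2.e and 2.f]{LT} for these facts.

All closed hyperplanes of $X$ are isomorphic, so it is enough to find one which is admissible. If $X$ has a complemented $J_p$ they are isomorphic to $X$. If $X$ contains $c_0$, take the kernel of an extension of the first coordinate functional.
\end{proof}

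\section{Some Lipschitz equivalences.}
We look at the plane, at $c_0$ and at $\ell_1$ before treating the general case.

\begin{example}\label{plane}
Let $a,b,q,q'$ be real numbers with $a+b=q+q'$. Then $a-q'=q-b$, and therefore
\begin{equation}\label{swap}
q'=\min(q,a)\quad\Longleftrightarrow\quad q=\max(b,q').
\end{equation}
Indeed both sides say that the smaller of $q-q'$ and $a-q'$ is zero. Hence
$$\beta(q,a)=\big(q+\min(q,a)-a,\ \min(q,a)\big)$$
is a bijection from $\R_+\times\R_+$ onto $\R\times\R_+$, with inverse
$$(b,q')\mapsto\big(\max(b,q'),\ \max(b,q')+q'-b\big).$$
Both maps are homogeneous and Lipschitz, so $\R_+\times\R_+\approx\R\times\R_+$.
\end{example}

We may think of $\beta$ as a machine which holds a number $q$, reads $a$, writes $b$ and goes on holding $q'$. A finite run always leaves a half-line in the machine. In an infinite run the number it holds dies out.

\begin{example}\label{czero}
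Put
$$\mathcal A=\{a\in\ell_\infty: a_n\geq0 \text{ for all } n,\ \liminf a_n=0\},\qquad \mathcal B=\{b\in\ell_\infty:\limsup b_n=0\}.$$
For $(t,a)\in\R_+\times\mathcal A$ define
\begin{equation}\label{forward}
q_n=\min(t,a_1,\dots,a_n)\quad(n\geq0),\qquad D'(t,a)=(q_{n-1}+q_n)_{n\geq1}.
\end{equation}
For $b\in\mathcal B$ define
\begin{equation}\label{backward}
q_n=\sup_{k>n}b_k\quad(n\geq0),\qquad D(b)=(q_{n-1}+q_n)_{n\geq1}.
\end{equation}
In both cases $q_n$ decreases to $0$, so $D$ and $D'$ take their values in $c_0$. We claim that
\begin{equation}\label{bijection}
(t,a)\mapsto D'(t,a)-a\qquad\text{and}\qquad b\mapsto\Big(\sup_kb_k,\ D(b)-b\Big)
\end{equation}
are mutually inverse bijections between $\R_+\times\mathcal A$ and $\mathcal B$, and that $D'(t,a)=D(b)$ when $(t,a)$ corresponds to $b$.

Start with $(t,a)$ and let $b=D'(t,a)-a$, which is in $\mathcal B$. We have $q_n=\min(q_{n-1},a_n)$, so $q_{n-1}=\max(b_n,q_n)$ by \eqref{swap}. Iterating, $q_n=\max(b_{n+1},\dots,b_N,q_N)$ for all $N>n$. Since $q_N\to0$ and $\sup_{k>n}b_k\geq0$, the numbers \eqref{forward} and \eqref{backward} coincide.

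Start instead with $b$ and let $t=q_0$ and $a=D(b)-b$. Then $a_n\geq q_n\geq0$ and $\liminf a_n=0$, so $a\in\mathcal A$. We have $q_{n-1}=\max(b_n,q_n)$, so $q_n=\min(q_{n-1},a_n)$ by \eqref{swap}. Again \eqref{forward} and \eqref{backward} coincide, and the claim is proved.

The maps $D$ and $D'$ are homogeneous, and directly from the definitions
\begin{equation}\label{supest}
\begin{aligned}
\|D(b)-D(\tilde b)\|_\infty&\leq2\|b-\tilde b\|_\infty,\\
\|D'(t,a)-D'(\tilde t,\tilde a)\|_\infty&\leq2|t-\tilde t|+2\|a-\tilde a\|_\infty .
\end{aligned}
\end{equation}
As $a+b\in c_0$, we have $b\in c_0$ exactly when $a$ is in the positive cone $c_0^+$. Consequently
$$c_0\approx\R_+\times c_0^+\approx c_0^+ .$$
\end{example}

\begin{example}\label{ellone}
The same formulas work in $J_p$, and so in $\ell_1$ if a summable sequence is represented by its tail sums. Let $b,\tilde b\in J_p$, with $q,\tilde q$ given by \eqref{backward}. We have $q_n=\max(b_{n+1},q_{n+1})$. By \eqref{maxmin} the sequences $u_n=q_n-\tilde q_n$ and $v_n=b_{n+1}-\tilde b_{n+1}$ satisfy the second condition of Lemma \ref{between}.

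Next let $t,\tilde t\geq0$ and let $a,\tilde a\in J_p$ be non-negative, with $q,\tilde q$ given by \eqref{forward}. Then $u=q-\tilde q$ and $v=(t-\tilde t,a_1-\tilde a_1,a_2-\tilde a_2,\dots)$ satisfy the first condition. Together with \eqref{shift} the lemma yields
\begin{equation}\label{varest}
\begin{aligned}
\var_p\big(D(b)-D(\tilde b)\big)&\leq2\var_p(b-\tilde b),\\
\var_p\big(D'(t,a)-D'(\tilde t,\tilde a)\big)&\leq2|t-\tilde t|+4\var_p(a-\tilde a).
\end{aligned}
\end{equation}
Comparing with $0$ we see that $D(b)$ and $D'(t,a)$ are in $J_p$. Thus $J_p\approx\R_+\times(J_p\cap\mathcal A)$.
\end{example}

In these examples $b$ differs from $-a$ by an element of $c_0$, respectively $J_p$. This is what allows us to carry out the construction inside a larger space.

\section{The height of a vector.}
Let $X$ be admissible. We are going to describe its points by a height, which is an arbitrary non-negative number, and a point of height zero.

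\begin{theorem}\label{split}
There is a closed cone $C\subset X$ such that $X\approx\R_+\times C$.
\end{theorem}

We first need a way of reading a sequence off a vector. Put $(E,\hat E)=(c_0,\ell_\infty)$ if $X$ contains $c_0$. Otherwise put $(E,\hat E)=(J_p,J_p)$, where $J_p$ is complemented in $X$.

\begin{lemma}\label{reader}
There are a bounded linear map $i:E\to X$ and a homogeneous Lipschitz map $Q:X\to\hat E$, with values in $\mathcal B$, such that
$$Q(x+i(e))=Q(x)+e\qquad\text{for all }x\in X,\ e\in E.$$
\end{lemma}
\begin{proof}
Let $i$ be an isomorphism onto the given subspace. There is a bounded linear map $P:X\to\hat E$ with $P(i(e))=e$. For $c_0$ we obtain it by extending the coordinate functionals with the Hahn--Banach theorem, and for $J_p$ from a projection. Set
$$Q(x)_n=(Px)_n-\limsup_k\,(Px)_k .$$
The upper limit is homogeneous and $1$-Lipschitz on $\ell_\infty$, and it does not change when a null sequence is added. In the case of $J_p$ it vanishes, so that $Q=P$.
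\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
The \emph{height} of $x\in X$ is $h(x)=\sup_nQ(x)_n$. It is non-negative, homogeneous and Lipschitz. Let $C=\{y\in X:h(y)=0\}$, so that $y\in C$ if and only if $-Q(y)\in\mathcal A$. Define
$$\Phi(x)=\big(h(x),\ x-i(D(Qx))\big),\qquad \Psi(t,y)=y+i\big(D'(t,-Qy)\big)$$
for $x\in X$ and $(t,y)\in\R_+\times C$. By \eqref{supest} or \eqref{varest} both maps are well defined and Lipschitz, and they are homogeneous.

Take $x\in X$. Let $(t,a)$ correspond to $b=Qx$ under \eqref{bijection}, and let $y=x-i(D(b))$. Then $t=h(x)$, and $Qy=b-D(b)=-a$ by Lemma \ref{reader}. So $y\in C$. Since $D'(t,a)=D(b)$ we get $\Psi(\Phi(x))=x$.

Conversely take $(t,y)\in\R_+\times C$. Let $a=-Qy$, let $b$ correspond to $(t,a)$, and let $x=\Psi(t,y)$. Then $Qx=-a+D'(t,a)=b$. So $h(x)=t$, and $D(b)=D'(t,a)$ gives $\Phi(x)=(t,y)$.
\end{proof}

One half-line is enough to turn any other half-line into a line.

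\begin{proposition}\label{absorb}
If $X$ is admissible then $X\times\R_+\approx X\times\R$.
\end{proposition}
\begin{proof}
By Theorem \ref{split} and Example \ref{plane},
\[X\times\R_+\approx C\times\R_+\times\R_+\approx C\times\R_+\times\R\approx X\times\R .\qedhere\]
\end{proof}

\section{Equivalence of the ball and the sphere.}
We can now give the main result.

\begin{theorem}\label{main}
Let $X$ be an admissible Banach space, for instance one containing $c_0$ or a complemented copy of $\ell_1$.
\begin{enumerate}
\item Every closed half-space of $X$ is Lipschitz equivalent to $X$.
\item $B_X\sim S_{X\oplus\R}$. If $X$ is isomorphic to $X\oplus\R$ then $B_X\sim S_X$. This is the case when $X$ is separable, or a dual space, or has a complemented copy of $\ell_1$.
\item $B_X$ is Lipschitz homogeneous.
\item There is a Lipschitz map $\sigma:B_X\to B_X$ with $\sigma\circ\sigma=\mathrm{id}$ and $\inf_{x\in B_X}\|\sigma(x)-x\|>0$.
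\item $\{x\in X:\|x\|\geq1\}\sim X$.
\end{enumerate}
\end{theorem}

All five statements will be deduced from Proposition \ref{absorb}. The passage between half-spaces, balls and spheres is elementary and in the spirit of \cite{Na}. It rests on Lemma \ref{radial} and on three more lemmas, valid in any Banach space $Z$ of dimension at least two.

\begin{lemma}\label{sphere}
$S_Z$ is Lipschitz homogeneous.
\end{lemma}
\begin{proof}
Let $u,v\in S_Z$ and let $W$ be a two-dimensional subspace containing them. An Auerbach basis of $W$ provides a projection onto $W$ of norm at most $2$, and a Euclidean norm with $\|w\|\leq|w|\leq2\|w\|$ on $W$. Choose a Euclidean similarity of $W$ fixing $0$ and taking $u$ to $v$. Its ratio is between $1/2$ and $2$. Extend it by the identity on the kernel of the projection. The resulting operator and its inverse are bounded by an absolute constant, and Lemma \ref{radial} applies.
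\end{proof}

For $x\neq0$ let $I(x)=x/\|x\|^2$. This is an involution of $Z\setminus\{0\}$.

\begin{lemma}\label{inversion}
Let $A,A'\subset Z$ contain $0$ and let $g:A\to A'$ be a Lipschitz equivalence with $g(0)=0$. Then the closures of $I(A\setminus\{0\})$ and $I(A'\setminus\{0\})$ are Lipschitz equivalent.
\end{lemma}
\begin{proof}
For $0<\|x\|\leq\|y\|$ write
$$I(x)-I(y)=\frac{x-y}{\|y\|^2}+\frac{(\|y\|-\|x\|)(\|y\|+\|x\|)}{\|x\|^2\,\|y\|^2}\,x .$$
This gives the second of the inequalities
$$\frac{\|x-y\|}{3\|x\|\,\|y\|}\leq\|I(x)-I(y)\|\leq\frac{3\|x-y\|}{\|x\|\,\|y\|},$$
and the first is the second applied to $I(x)$ and $I(y)$. Let $g$ and $g^{-1}$ be $L$-Lipschitz. Then $\|g(x)\|\geq\|x\|/L$, and so $I\circ g\circ I$ is $9L^3$-Lipschitz. The same is true of its inverse, and both extend to the closures.
\end{proof}

\begin{lemma}\label{gauge}
If $U\subset Z$ is non-empty, bounded, open and convex, then $Z\setminus U\sim\{x\in Z:\|x\|\geq1\}$.
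\end{lemma}
\begin{proof}
We may assume $0\in U$. The gauge $\mu$ of $U$ is Lipschitz, and on $S_Z$ it lies between two positive constants. Hence $x\mapsto\mu(x)x/\|x\|$ and its inverse $x\mapsto\|x\|x/\mu(x)$ are Lipschitz. The first map takes $\{\mu\geq1\}=Z\setminus U$ onto $\{\|x\|\geq1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) A closed half-space is affinely isomorphic to $X_0\times\R_+$ for a closed hyperplane $X_0$. This hyperplane is admissible by Lemma \ref{hyper}. So $X_0\times\R_+\approx X_0\times\R\approx X$ by Proposition \ref{absorb}.

(2) Give $X\oplus\R$ the norm $\|x\|+|s|$. By Proposition \ref{absorb} and Lemma \ref{radial} its unit sphere is Lipschitz equivalent to
$$S_{X\oplus\R}\cap(X\times\R_+)=\{(x,1-\|x\|):x\in B_X\}.$$
This is the graph of a Lipschitz function on $B_X$, so it is Lipschitz equivalent to $B_X$. Isomorphic spaces have Lipschitz equivalent spheres, again by Lemma \ref{radial}. The last sentence of (2) is contained in Lemma \ref{hyper}.

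(3) This follows from (2) and Lemma \ref{sphere}.

(4) Let $g:B_X\to S_{X\oplus\R}$ be a Lipschitz equivalence, with Lipschitz constant $L$, and put $\sigma(x)=g^{-1}(-g(x))$. This is a Lipschitz involution, and $L\|\sigma(x)-x\|\geq\|2g(x)\|=2$.

(5) Let $f$ be a functional of norm one and let $A=\{f\leq1\}$. By (1) there is a Lipschitz equivalence $g:A\to X$, and after a translation $g(0)=0$. The closure of $I(X\setminus\{0\})$ is $X$. The closure of $I(A\setminus\{0\})$ is $X\setminus U$, where
$$U=\{y\in X:\|y\|^2<f(y)\}.$$
The set $U$ is non-empty, bounded, open and convex. Lemmas \ref{inversion} and \ref{gauge} finish the proof.
\end{proof}

Some hypothesis on $X$ is needed for $B_X\sim S_X$. Suppose that $X$ is separable and reflexive and that $g:B_X\to S_X$ is a Lipschitz equivalence. Then $g$ is G\^ateaux differentiable at some interior point $x$ \cite[Chapter 6]{BL}, and the derivative is an isomorphic embedding. If $f$ is a norming functional for $g(x)$ then $f\circ g$ is maximal at $x$, so the derivative takes its values in $\ker f$. This is impossible for the space of Gowers and Maurey \cite{GM}, which is not isomorphic to any of its proper subspaces.

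We close with two consequences which come from applying our maps in infinitely many coordinates at once. Let $Z$ be one of $c_0$, $\ell_1$, $\ell_\infty$, $L_1[0,1]$. For a closed subset $A$ of a Banach space with $0\in A$, let $Z(A)$ be the set of $A$-valued sequences, or strongly measurable functions, whose pointwise norm belongs to $Z$. It has the metric of the corresponding vector-valued space. A Lipschitz equivalence $A\to A'$ fixing $0$ acts pointwise as a Lipschitz equivalence $Z(A)\to Z(A')$, and homogeneity is preserved.

\begin{theorem}\label{cones}
For $Z=c_0$, $\ell_1$, $\ell_\infty$ or $L_1[0,1]$ the positive cone satisfies $Z^+\approx Z$. In particular the set of probability vectors in $\ell_1$ is Lipschitz equivalent to $S_{\ell_1}$ and to $B_{\ell_1}$.
\end{theorem}
\begin{proof}
Let $Y=\ell_1$ if $Z=L_1[0,1]$, and $Y=Z$ otherwise. Then $Y$ is admissible and $Z(Y)$ is isomorphic to $Z$. Also $Z$ is lattice isomorphic to $Z\times Z$. By Example \ref{plane},
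$$Z^+\approx Z(\R_+\times\R_+)\approx Z(\R\times\R_+)\approx Z\times Z^+ .$$
By Proposition \ref{absorb},
$$Z\times Z^+\approx Z(Y\times\R_+)\approx Z(Y\times\R)\approx Z .$$
The last assertion follows from Lemma \ref{radial} and Theorem \ref{main}.
\end{proof}

The space $c_0$ also absorbs bounded factors.

\begin{theorem}
$c_0\times[0,1]\sim c_0$ and $c_0\times B_{c_0}\sim c_0$.
\end{theorem}
\begin{proof}
Let $H=(-\infty,1]$. In \eqref{bijection} we have $t=\sup_kb_k$, so Example \ref{czero} gives
$$c_0(H)\sim[0,1]\times c_0^+\sim[0,1]\times c_0 .$$
Identify $H$ with $\R_+$ by $s\mapsto1-s$. Since $\beta(1,1)=(1,1)$, Example \ref{plane} and a translation of $\R$ give an equivalence $H\times H\to\R\times H$ fixing $0$. By Theorem \ref{main}(1) and a translation there is an equivalence $c_0\times H\to c_0$ fixing $0$. Therefore
$$c_0(H)\sim c_0(H\times H)\sim c_0\times c_0(H)\sim c_0(c_0\times H)\sim c_0(c_0)\sim c_0 ,$$
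which proves the first assertion. It provides an equivalence $c_0\times[-1,1]\to c_0$, which we may take to fix $0$. Hence
\[c_0\times B_{c_0}\sim c_0(c_0\times[-1,1])\sim c_0(c_0)\sim c_0 .\qedhere\]
\end{proof}

\end{document}
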